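# KPZ universality for directed polymers in dimension 1+1 at high temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the directed polymer in dimension $1+1$ in an i.i.d. environment with an exponential moment. We prove that there is $\beta_0>0$ such that the free energy has GUE Tracy–Widom fluctuations along every sequence $\beta_n\le\beta_0$ with $n\beta_n^4\to\infty$. This includes all the scalings $\beta_n=n^{-\alpha}$ with $0<\alpha<1/4$. It also includes fixed $\beta\le\beta_0$, for which we obtain convergence to the directed landscape. The proof shows that a polymer which is close to the landscape at one scale is closer at the next, once three parameters are adjusted.

## 1. Introduction

Let $\omega(i,x)$ be i.i.d. with mean zero, variance one and $\mathbb E e^{c|\omega|}<\infty$ for some $c>0$. Put $\lambda(\beta)=\log\mathbb Ee^{\beta\omega}$. For a simple random walk $S$ with law $\mathbf P$, define
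$$Z^\omega(m,y;n,x;\beta)=\mathbf P\Big[e^{\beta\sum_{i=m+1}^n\omega(i,S_i)}\mathbf 1\{S_n=x\}\,\Big|\,S_m=y\Big].$$
Write $Z_n^\omega(x;\beta)=Z^\omega(0,0;n,x;\beta)$ and $Z^\omega_n(\beta)=\sum_xZ_n^\omega(x;\beta)$.

Alberts, Khanin and Quastel [AKQ] proved that at inverse temperature $\beta n^{-1/4}$ these partition functions converge to the solution of the stochastic heat equation. Together with [ACQ], this gives Tracy–Widom fluctuations when first $n\to\infty$ and then $\beta\to\infty$. They call this *weak universality*. They conjectured the exponents $\chi=\frac13(1-4\alpha)$ and $\zeta=\frac23(1-\alpha)$ at inverse temperature $\beta n^{-\alpha}$, $0\le\alpha<1/4$. They also stated *strong universality*, the Tracy–Widom limit at fixed $\beta$, as their Conjecture 2.6.

Dey and Zygouras [DeZ] weakened the moment assumption at $\alpha=1/4$. For $\alpha<1/4$, Krishnan and Quastel [KQ] treated weights that match many moments of the solvable log-gamma polymer [Se, BCR]. For general weights the best result we know is due to Ransford [R], who covered $1/5<\alpha<1/4$ and conjectured that his estimates extend to $\alpha>2/17$. At fixed temperature the Tracy–Widom limit has been known only for solvable weights.

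We prove the following.

- The Tracy–Widom limit and the conjectured exponents hold for every $0<\alpha<1/4$, and also when $\beta_n\to0$ arbitrarily slowly.
- Strong universality holds for every sufficiently small fixed $\beta$.

Section 2 states the result and describes the proof. Section 3 collects facts about the directed landscape. Sections 4 and 5 define and localize a distance between the polymer and the landscape. Section 6 analyzes the linearized problem, and Section 7 completes the proof. Section 8 discusses what remains open. Some a priori estimates are proved in the Appendix.

## 2. Formulation of main results

### 2.1. The main theorem

Let $\mathcal L_{s,t}(x,y)$ be the directed landscape [DOV]. Thus $\mathcal L_{0,1}(0,x)+x^2$ is the Airy$_2$ process, and $\mathcal L_{0,1}(0,0)$ has the GUE Tracy–Widom distribution function $F$. Throughout, $n$ is even and $[x]$ is the even integer nearest to $x$.

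**Theorem 2.1.** *There are $\beta_0>0$ and functions $f$, $a>0$, $b>0$ on $(0,\beta_0]$, depending on the law of $\omega$, with*
$$f(\beta)=\lambda(\beta)-\tfrac16\beta^4+o(\beta^4),\qquad a(\beta)\sim2^{1/3}\beta^{4/3},\qquad b(\beta)\sim2^{2/3}\beta^{2/3}\qquad(\beta\to0),$$
*such that the following holds. Let $\beta=\beta_n\in(0,\beta_0]$ satisfy $n\beta_n^4\to\infty$.*

1. *In the sense of finite dimensional distributions in $x$,*
$$\frac{\log\big(\beta^{-2}Z_n^\omega([b(\beta)n^{2/3}x];\beta)\big)-nf(\beta)}{a(\beta)n^{1/3}}\xrightarrow{(d)}\mathcal L_{0,1}(0,x).$$
*In particular the limit at $x=0$ has law $F$.*

2. *The variable $(\log Z_n^\omega(\beta)-nf(\beta))/(a(\beta)n^{1/3})$ converges in law to $\max_x\mathcal L_{0,1}(0,x)$. Under the averaged polymer measure, $S_n/(b(\beta)n^{2/3})$ converges in law to the maximizer.*

3. *If $\beta$ is fixed then, jointly at finitely many rational points,*
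$$\frac{\log Z^\omega([ns],[bn^{2/3}x];[nt],[bn^{2/3}y];\beta)-n(t-s)f}{an^{1/3}}\xrightarrow{(d)}\mathcal L_{s,t}(x,y).$$

*Remark.* The maximum in part 2 is $2^{-2/3}$ times a GOE Tracy–Widom variable [J]. The coefficient $-1/6$ agrees with [Na]. Taking $\beta_n=\beta n^{-\alpha}$ gives the exponents conjectured in [AKQ].

### 2.2. Ideas of the proof

By [AKQ] and Wu's theorem [W], a polymer with small $\beta$ is close to the landscape at a large multiple of the time scale $\beta^{-4}$. We show that the distance contracts when the scale doubles.

If it did not, dividing the difference of the two laws by their distance would produce in the limit a first order deformation of the landscape. Locality and Brownian excursion theory show that such deformations form a space of dimension at most three. Changing the height scale, the time scale and the drift already accounts for three dimensions. So fitting these parameters leaves no deformation, which is a contradiction.

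Several ideas come from earlier work. Lindeberg exchange was used for polymers in [KQ, R]. Dauvergne and Zhang [DZ] exchange time slabs and use spatial separation to characterize the landscape. Quastel and Sarkar [QS] compare a nonsolvable semigroup with a solvable one. Proving an estimate by blow-up and a Liouville theorem is a method from regularity theory [Si]. The boundary expansion in Section 6 is in the spirit of Siegmund's corrected diffusion approximation [Sg].

## 3. The directed landscape

### 3.1. Background

Functions $h,g:\mathbb R\to[-\infty,\infty)$ are upper semicontinuous. They converge if their hypographs converge locally in the Hausdorff sense. The support of $h$ is the closure of $\{h>-\infty\}$. We say that $h$ has *size* at most $R$, where $R\ge2$, if $h(x)\le R-|x|/R$ for all $x$. Sets of bounded size are compact.

We write $\circ$ for max-plus composition, so that $h\circ\mathcal L\circ g=\sup_{x,y}[h(x)+\mathcal L(x,y)+g(y)]$. Put
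$$P_t(h,g)=\mathbb P(h\circ\mathcal L_{0,t}\circ g\le0).$$

We use the following facts from [DOV]. The landscape has independent increments and composes under $\circ$. It is invariant under $1{:}2{:}3$ scaling, translation, shear, reflection and time reversal. There is a variable $\Xi$ with $\mathbb P(\Xi>u)\le Ce^{-cu^{3/2}}$ such that
$$\Big|\mathcal L_{s,t}(x,y)+\frac{(x-y)^2}{t-s}\Big|\le\Xi\,(t-s)^{1/3}\log^2\Big(2+|x|+|y|+|s|+|t|+\frac1{t-s}\Big).\tag{3.1}$$
The stationary field $\mathcal L_{0,1}(x,y)+(x-y)^2$ has modulus of continuity $\sqrt{r\log(4/r)}$ on a unit square, up to a random factor with the same tail. We include this modulus when we refer to (3.1).

For $h,g$ bounded above and supported in $[-L,L]$, the formula of [MQR, Section 4], with the identification in [NQR], reads
$$P_t(h,g)=\det(I-H_hS_tH_g^*S_t).\tag{3.2}$$
Here $H_h$ is the transition kernel across $[-L,L]$ of a Brownian motion of variance $2$, on the event that it hits the hypograph of $h$, and
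$$S_t(u,w)=t^{-1/3}e^{-16L^3/(3t^2)+2L(u+w)/t}\operatorname{Ai}\big(4L^2t^{-4/3}-t^{-1/3}(u+w)\big).$$

For $\kappa\ne0$, let $\nu_\kappa$ be the $\sigma$-finite measure on paths $W$ under which $W(0)$ has density $e^{-2\kappa u}$, and independent Brownian motions of variance $2$ and drift $-2\kappa$ run outward from the origin. On any interval $[x,y]$ it equals Wiener measure with Lebesgue starting point, weighted by $e^{-\kappa W(x)-\kappa W(y)-\kappa^2(y-x)}$. It is therefore translation invariant. Put $\nu=\nu_1$.

### 3.2. Regularity of the transition probabilities

**Lemma 3.1.** *Let $h,g\le K$ be supported in $[-L,L]$, and let $t$ range over a compact subset of $(0,\infty)$. Constants may depend on $K$, $L$ and this subset.*

(a) *$P_t(h,g)$ is continuous in $(h,g)$ and Lipschitz in $t$, and $P_t(h/\sigma,g/\sigma)$ is Lipschitz in $\sigma\in[\frac12,2]$. For $a\le1$ we have $\mathbb P(|h\circ\mathcal L_{0,t}\circ g|\le a)\le Cae^{\sup g}$.*

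(b) *The law of $(h\circ\mathcal L_{0,t})\vee(-K)$ on $[-L,L]$ is continuous in $(h,t)$ in total variation. For some $\kappa<0$ it is dominated by $\sum_k(C^k/k!)\,\mathsf m_k$. Here $\mathsf m_k$ is the image of $\nu_\kappa^{\otimes k}$, restricted to paths with $\min_{[-L,L]}W_j\le K$, under the map $(W_j)\mapsto(-K)\vee\max_j(-W_j)$.*

*Proof.* For $\kappa<0$ with $|\kappa|$ large, $|S_t|+|\partial_tS_t|\le Ce^{|\kappa|(u+w)}$. Expand (3.2). Its $k$th term contains two $k\times k$ determinants of $S_t$ and a factor $k!^{-2}$. Hadamard's inequality gives
$$P_t(h,g)=\sum_k\int J_{k,t}\prod_{i=1}^k\mathbf 1\{\min(W_i-h)\le0\}\,\mathbf 1\{\min(W_i'-g)\le0\}\,d\nu_\kappa^{\otimes2k},$$
where $J_{k,t}$ does not depend on $h,g$ and $|J_{k,t}|+|\partial_tJ_{k,t}|\le C^k/k!$.

The paths with $\min_{[-L,L]}W\le K$ have finite mass. So changing $h$ changes the sum by at most $C$ times the mass of the paths that hit exactly one of the two hypographs, and likewise for $g$. This mass tends to zero under convergence of $h$. Integrating first over the height $W(0)$ shows that it is $O(|\sigma-\sigma'|)$ for $h/\sigma$ and $h/\sigma'$, and $O(ae^{\sup g})$ for $g\pm a$. This proves (a).

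For finitely supported $g<K$, write the indicator involving $W'$ as $\mathbf 1\{\min W'\le K\}(1-\mathbf 1\{-W'<-g\})$ and expand the product. This expresses the law in (b) as an absolutely convergent signed mixture of laws of maxima. Both assertions follow. ∎

**Lemma 3.2.** *If $h,g$ have size at most $R$ and $X=h\circ\mathcal L_{0,1}\circ g$, then $\mathbb P(|X|\le a)\le CR^Ca$.*

*Proof.* Assume $a\le1$. Let $h_j=h\circ\mathcal L_{0,1-2^{-j}}$ and
$$O_j=2^{j/3}\sup_{x,y}\,[h_j(x)+g(y)-2^j(x-y)^2].$$
Using the optimal pair $(x,y)$ and its midpoint gives $O_{j+1}\ge2^{1/3}O_j+\chi$ and $2^{j/3}X\ge O_j+\chi'$, where $\chi,\chi'$ have law $F$ given the past.

Let $J$ be the first $j$ with $O_j\le K$. Given $p$, for $K$ large we get inductively $\mathbb E[e^{-O_j};J\ge j]\le2^{-pj}$ for $j\ge1$. Hence $\mathbb P(J=j)\le e^K2^{-pj}$. If $k$ is maximal with $2^{k/3}a\le1$, we also get $\mathbb P(J>k,X\le a)\le C2^{-pk}\le Ca$.

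On $\{J=j\le k\}$, rescale the remaining time to one and split $h_j$ and $g$ into unit intervals. For each pair of intervals, use shear invariance and Lemma 3.1(a). Summing over pairs bounds the conditional probability of $|X|\le a$ by $Ca2^{j/3}R_j^4$, where $R_j$ is the size after rescaling. By (3.1), $\mathbb ER_j^8\le C(2^jR)^C$. Apply Cauchy–Schwarz and sum over $j$, with $p$ large. ∎

### 3.3. Brownian motion above a floor

**Lemma 3.3.** *Let $r<1$. Let $N_r$ count the intervals $[jr^2,(j+1)r^2]\subset[-1/r,1/r]$ that contain a point where $W\le\varphi+r$. For $k\ge1$ and $\varepsilon>0$,*
$$\int_{W\ge\varphi}N_r^k\,d\nu_\kappa\le Cr^{1-\varepsilon}$$
*in each of two cases:*

- *$\kappa=1$ and $\varphi(0)\ge-K$, with $C=C_{k,\varepsilon}e^{2K}$;*
- *$\kappa<0$ and $\varphi\le K$ is supported in $[-L,L]$, with $C$ depending on $k,\varepsilon,\kappa,K,L$.*

*Proof.* Fix $k$ intervals. Subtract from $W$ a bump with values in $[0,2r]$ that equals $2r$ on these intervals and vanishes outside their triples. Its Cameron–Martin norm is bounded. The event that $W\ge\varphi$ and all $k$ intervals are counted is mapped into the following event $E$: we have $W\ge\varphi-2r$, and $W<\varphi$ somewhere in each interval and nowhere outside their triples.

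These events lie in a set of finite mass, namely $\{W(0)\ge-K-2\}$ or $\{\min_{[-L,L]}W\le K+1\}$, on which the Cameron–Martin density has all moments. So the original event has mass at most $C\nu_\kappa(E)^{1-\varepsilon'}$ for any $\varepsilon'>0$.

The events $E$ have bounded overlap. Their union lies in $\{-2r\le\inf(W-\varphi)<0\}$, which has mass $O(r)$ because a vertical shift multiplies $\nu_\kappa$ by an exponential. Sum over the $O(r^{-3k})$ choices by Hölder's inequality. ∎

The next lemma says that the class of Brownian motions above a floor is preserved by the evolution. Without the floor it is a form of Rains's exponential moment identity; see [EJS].

**Lemma 3.4.** *Let $\varphi$ be finitely supported with $\varphi(0)>-\infty$. There are constants $c_s$, bounded for $s\le1$, such that for all measurable $G\ge0$,*
$$\int_{h\ge\varphi}\mathbb E\,G(h\circ\mathcal L_{0,s})\,\nu(dh)=c_s\,\mathbb E\int_{h\ge\varphi\circ\mathcal L_{0,s}}G(h)\,\nu(dh).$$

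*Proof.* Consider the TASEP height function $H$ on $[-M,M]$ with frozen ends, in which local maxima become local minima at rate one. Weight $H$ by $\exp(-\epsilon^{1/2}(H(M)+H(-M)))$. Flips preserve this weight. So the adjoint generator is the generator of the opposite flips, plus the potential $\#\text{minima}-\#\text{maxima}$.

This potential is half the difference of the two end slopes. As $M\to\infty$, its Feynman–Kac factor is bounded and becomes independent of the process near the origin. On the line, therefore, the adjoint of the semigroup is a constant times the semigroup of the opposite flips.

Under $1{:}2{:}3$ scaling the weighted measure tends to $\nu$, and TASEP tends to $h\mapsto h\circ\mathcal L_{0,s}$ [MQR, NQR]. Testing with bounded continuous local functions that vanish for large $|h(0)|$, we obtain
$$\int G_0(h)\,\mathbb EG(h\circ\mathcal L_{0,s})\,d\nu=c_s\int G(h)\,\mathbb EG_0\big(-((-h)\circ\mathcal L_{0,s})\big)\,d\nu.$$
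The constants converge because both integrals have positive finite limits for suitable test functions. The identity extends to all $G_0,G\ge0$. Take $G_0=\mathbf 1\{h\ge\varphi\}$ and use time reversal of $\mathcal L$.

Finally take $G=1$. By (3.1), $\varphi\circ\mathcal L_{0,s}\le C-3|x|$ with probability at least $1/2$, uniformly in $s\le1$. This bounds $c_s$. ∎

## 4. Comparing the polymer with the landscape

### 4.1. Kernels

Let $n_\beta=[1/(2\beta^4)]$. Given $\theta=(\sigma,\tau,v)$ with $|\sigma-1|,|\tau-1|\le10^{-3}$ and $|v|\le1$, define
$$Z_{s,t}(x,y)=\frac{e^{-(t-s)(n_\beta\lambda(\beta)+v)}}{2\beta^2}Z^\omega\big(n_\beta s,[x/\beta^2];n_\beta t,[y/\beta^2];\beta\big),\qquad \mathsf Z_{s,t}=e^{\sigma\mathcal L_{\tau s,\tau t}}.$$
The kernels $Z$ compose exactly with respect to Lebesgue measure. From now on $\mathcal L$ and $P$ include the parameters $\sigma,\tau$; the results of Section 3 hold uniformly in them. We also allow $Z$ to be of *landscape type*, that is, $e^{v(t-s)}$ times a kernel $\mathsf Z$ with other parameters.

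For finite measures $\mu,\mu'$ write $\mu Z\mu'=\iint Z\,d\mu\,d\mu'$. Let $\mu Z$ and $Z\mu'$ be the measures whose densities are the partial integrals. Put
$$\Pi^Z_t(\mu,\mu')=\mathbb Ee^{-\mu Z_{0,t}\mu'},\qquad\Delta_t=\Pi^Z_t-\Pi^{\mathsf Z}_t.$$

A *scale* is a power of two. A *box* at scale $t$ is an interval $t^{2/3}[x-1,x+1]$. The *profile* of $\mu$ at scale $t$ is
$$h_\mu(x)=t^{-1/3}\log\mu\big(t^{2/3}[x-1,x+1]\big).$$
The size of $\mu$ is the size of its profile, and the size of a pair is the larger of the two sizes. When we work at scale $t$, positions are in units of $t^{2/3}$. We also use $\mu^\flat(x)=\log\mu([x-1,x+1])$.

Let $\mathcal Z$ be the fundamental solution of $\partial_t\mathcal Z=\frac14\partial_x^2\mathcal Z+\dot W\mathcal Z$, and let
$$\mathfrak h^t(x,y)=t^{-1/3}\log\big(e^{t/12}\mathcal Z_{0,t}(t^{2/3}x,t^{2/3}y)\big).$$
We use three inputs.

- **(I1)** For $v=-1/12$ and fixed $t$, the kernel $Z_{0,t}$ converges in law to $e^{t/12}\mathcal Z_{0,t}$, locally uniformly, as $\beta\to0$ [AKQ, Theorem 2.7]. The limit is continuous and positive [AJRS].
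- **(I2)** As $t\to\infty$, $\mathfrak h^t$ converges in law to the standard $\mathcal L_{0,1}$, locally uniformly [W].
- **(I3)** The field $\mathfrak h^t(x,y)+(x-y)^2$ is stationary [AJRS]. Uniformly in $t\ge1$, the variables $-\mathfrak h^t(0,0)$ and $\sup_{|y|\le2}\mathfrak h^t(0,y)$ have upper tails at most $Ce^{-cu^{3/2}}$ [CG, CGH].

By planarity, $\mathfrak h^t(x,y)+\mathfrak h^t(-1,1)\le\mathfrak h^t(-1,y)+\mathfrak h^t(x,1)$ on $[-1,1]^2$. So (I3) also bounds the supremum over both variables.

### 4.2. A priori bounds

Let $U(d)=0.995d^2$ for $|d|\le V$, continued by its tangent lines. Consider the following bounds, for all probability measures $\mu,\mu'$ on boxes at scale $t$ whose centers are at distance $d$:
$$\mathbb E(\mu Z_{0,t}\mu')^{t^{-1/3}}\le C_0e^{-U(d)},\tag{U}$$
$$\mathbb E(\mu Z_{0,t}\mu')^{-t^{-1/3}}\le C_0e^{1.005d^2}\qquad(|d|\le V).\tag{L}$$
By (3.1), (I3) and Jensen's inequality, we can fix $C_0$, independent of $V$, so that all the $\mathsf Z$ and $e^{t/12}\mathcal Z$ satisfy these bounds with $C_0/8$. We then fix $V$ large.

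We call $Z$ *admissible up to $t$* if (U) and (L) hold at all scales in $[2,t]$. This is assumed from here to the end of Section 6, and no constant depends on $\beta$ or $t$. For a random kernel $K$, let $\|K\|_t(x,y)$ be the supremum of $\mathbb E(\mu K\mu')^{t^{-1/3}}$ over probability measures on the boxes at $x$ and $y$. An event has *overwhelming probability* (w.o.p.) if it fails with probability $O(R^{-p})$ for every $p$.

The next two lemmas hold for both $Z$ and $\mathsf Z$. They are proved in the Appendix.

**Lemma 4.1.**

(a) *Let $N\ge2$ be a power of two with $t/N\ge2$, and let $s\le t$ be a multiple of $t/N$. At scale $t$,*
$$h_{\mu Z_{0,s}}(y)\le\xi+2\log(2+|y|)+\sup_x\,[h_\mu(x)-3|x-y|],\qquad\mathbb Ee^\xi\le N^C.$$
*The same holds for $Z_{0,s}\mu$.*

(b) *The right side of (U) can be replaced by $C\exp(-0.99|d|\min(|d|,t^{1/10}))$. For $|d|\le t^{1/10}$, the left side of (L) is at most $Ce^{1.01d^2}$.*

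(c) *Let finitely many points $z$ cut the line into intervals $S_l$. One can couple $Z=Z_{0,t}$ with mutually independent copies $Z^{(l)}$ so that $|Z-Z^{(l)}|\le E$ on $S_l\times S_l$, and $Z+Z^{(l)}\le E$ when exactly one argument lies in $S_l$. Here $E=\sum_zE_z$ and $\|E_z\|_t(x,y)\le Ce^{-4|x-z|-4|y-z|}$.*

**Lemma 4.2.** *Fix $\eta>0$. Let $\mu$ have size at most $R$ at scale $t$, and total mass at least $e^{-Rt^{1/3}}$. Let $R^{300}\le t/\rho\le R^{500}\le t^{1/100}$. Then w.o.p. the profile $h$ of $\mu Z_{0,t}$ at scale $\rho$ satisfies*
$$h(y)\le h(x)+R^\eta+\tfrac12|x-y|\qquad\text{for all }y\text{ and all }|x|\le R^4(t/\rho)^{2/3}.\tag{4.1}$$

### 4.3. The exchange formula

**Lemma 4.3.** *Let $(\mu,\mu')$ have size at most $R$ at scale $t$, and let $t/N\le r\le t$. The numbers*
$$\Pi^{\mathsf Z}_r(\mu,\mu'),\qquad P_r(\mu^\flat,\mu'^\flat),\qquad\mathbb E\exp\Big(-\int e^{\mu^\flat\circ\mathcal L_{0,r}}\,d\mu'\Big)$$
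*agree up to $O((NR)^Ct^{-1/5})$. Moreover, with $\rho=t/N$ a scale,*
$$\Delta_t(\mu,\mu')=\sum_{i=1}^N\mathbb E\,\Delta_\rho\big(\mu Z_{0,(i-1)\rho},\,\mathsf Z_{i\rho,t}\mu'\big)+O\big((NR)^Ct^{-1/5}\big).\tag{4.2}$$

*Proof.* We may assume that $NR$ is at most a small power of $t$. By (3.1), outside an event of probability $O(t^{-p})$, points beyond distance $t^{0.7}$ contribute at most $e^{-t^{1/3}}$. Within that distance the landscapes vary by at most $t^{1/20}$ over unit intervals.

So the exponents in the first and third numbers equal $-e^{X+O(t^{1/10})}+O(e^{-t^{1/3}})$, where $X=\mu^\flat\circ\mathcal L_{0,r}\circ\mu'^\flat$. The same is true when $\mathsf Z_{0,r}$ is replaced by a product of two kernels of lengths at least $t/N$. Lemma 3.2 proves the first claim, and shows that splitting a landscape kernel costs the same error. Now replace the $N$ blocks one at a time. ∎

Errors of $t^{1/10}$ in a logarithm are invisible in profiles at scales above $t^{1/2}$. In such estimates we use the composition law for $\mathsf Z$ as if it were exact.

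Set $\gamma=1/20$. Let $q$ be a large absolute constant, fixed in Proposition 5.3. Define
$$\epsilon(t)=\sup_{\mu,\mu'}\frac{|\Delta_t(\mu,\mu')|}{\operatorname{size}(\mu,\mu')^q},\qquad\mathcal E(t)=\max\Big\{t^{-\gamma/2},\ \max_{r\le t}\,(r/t)^\gamma\epsilon(r)\Big\},$$
where $r$ runs over scales. In Sections 4 and 5, exponents written $R^C$ do not depend on $q$.

By Lemma 4.1(a), all moments of the sizes in (4.2) are polynomial in $NR$. So exceptional events of probability $O(R^{-p})$ for every $p$ contribute $O(\mathcal E(t)R^{-p})$ for every $p$, provided $N\le R^C$. We use this without further comment.

## 5. Localization

The estimates of this section are proportional to $\mathcal E(t)$. This is what lets them survive linearization.

Consider a pair with profiles $h,g$, and a *margin* $A$.

- The pair is *inactive* if $h(x)+g(y)-|x-y|\le-A$ for all $x,y$.
- It *overshoots* if $h(x)+g(x)\ge A$ for some $x$.
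- A point $z$ is a *gap* if $h(x)+g(y)-|x-z|-|y-z|\le-A$ for all $x,y$.

We write $\mu_\pm$ for the restrictions of $\mu$ to the two sides of $z$, and $\Pi_\pm=\Pi_t(\mu_\pm,\mu'_\pm)$.

**Lemma 5.1.** *Let all measures have size at most $R$, and let the margin be $R^\eta$. For all $\eta,p>0$, each of the following is $O(\mathcal E(t)R^{-p})$.*

1. *$\Delta_t(\mu,\mu')-\Delta_t(\tilde\mu,\mu')$, if $|\mu-\tilde\mu|\le\mu_0$ and $(\mu_0,\mu')$ is inactive. The same holds with the arguments exchanged.*
2. *$\Delta_t(\mu,\mu')$, if the pair overshoots.*
3. *$\Delta_t(\mu,\mu')-(\Pi^Z_-\Pi^Z_+-\Pi^{\mathsf Z}_-\Pi^{\mathsf Z}_+)$, if $z$ is a gap.*

*Proof.* We may take $\eta\le1/20$ and $R$ large. In each case let $x(t,R)$ be the supremum of the absolute value of the quantity.

Use $\min(1,y)\le y^{t^{-1/3}}$ and $e^{-y}\le y^{-t^{-1/3}}$, together with (U), (L) and Lemma 4.1(c). The part involving $Z$ and the part involving $\mathsf Z$ are then each $O(R^{-p})$ for all $p$. We call this the *absolute bound*. We claim also that
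$$x(t,R)\le2x(t/2,4R)+C\mathcal E(t)R^{-p}+CR^Ct^{-1/5}.\tag{5.1}$$
If $R^{C+p}\le t^{1/10}$, the last term is absorbed by the second. Otherwise the absolute bound already gives the lemma. Since $2^{1+\gamma}4^{-p}<1$ for $p\ge1$, induction on $t$ finishes the proof.

To prove (5.1), use (4.2) with $N=2$. One of the two measures is evolved for time $t/2$. By Lemma 4.1(a), w.o.p. inactive pairs stay inactive and gaps stay gaps, with a loss of at most a tenth of the margin. The logarithm in that lemma is harmless: it is $O(\log R)$ for $|y|\le R^3$, and beyond that the size bound applies.

An overshoot also persists. Choose a box at scale $t/2$ that carries half the relevant mass of the unevolved measure, and apply (L).

Passing to scale $t/2$ multiplies margins by $2^{1/3}$, and $0.9\cdot2^{1/3}>4^\eta$. The new sizes are w.o.p. at most $4R$. This proves (5.1) in cases 1 and 2.

In case 3, perform the same exchanges in the product $\Pi_-\Pi_+$, using independent environments for its two factors. Consider the exchange of the second block, and let $Z$ denote the first block. Set
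$$Q(\mu_1,\mu_2)=\Pi^Z_{t/2}(\mu_1,\mu'_-)\Pi^Z_{t/2}(\mu_2,\mu'_+)-\Pi^{\mathsf Z}_{t/2}(\mu_1,\mu'_-)\Pi^{\mathsf Z}_{t/2}(\mu_2,\mu'_+).$$
The contribution to be estimated is
$$\mathbb E\Delta_{t/2}(\mu Z,\mu')-\mathbb EQ(\mu_-Z^-,\mu_+Z^+),$$
where $Z^\pm$ are the independent copies in Lemma 4.1(c). W.o.p. the first integrand is within $x(t/2,4R)$ of $Q((\mu Z)_-,(\mu Z)_+)$.

The two sets of arguments of $Q$ differ by at most $2\mu E$. Since $z$ is a gap, the bound on $\|E\|$ shows that $(2\mu E,\mu')$ is w.o.p. inactive. Now write $Q=\Delta_-\Pi^Z_++\Pi^{\mathsf Z}_-\Delta_+$. Changing the arguments changes each $\Delta$ by $O(\mathcal ER^{-p})$, by case 1. It changes each $\Pi$ by $O(R^{-p-q})$, by the absolute bound, and this multiplies a factor $O(\mathcal ER^q)$. The exchange of the first block is symmetric. ∎

**Corollary 5.2.** *In the same setting, call an integer active if it is not a gap. Then*
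$$|\Delta_t(\mu,\mu')|\le C\mathcal E(t)\Big(R^{-p}+\sum_J|J|^q\Big),$$
*where $J$ runs over the maximal runs of consecutive active integers.*

*Proof.* Cut at the gaps adjacent to the runs; there are at most $R^C$ of them. By Lemma 5.1(3), each cut bounds $|\Delta|$ by the sum over the two sides, up to a negligible error. Pieces with no active integer are inactive, with the margin reduced by a constant. A piece containing a run $J$ has a gap at its end. After a translation and a replacement $(\mu,\mu')\to(e^c\mu,e^{-c}\mu')$, it has size at most $C|J|$. ∎

**Proposition 5.3.** *For a suitable absolute $q$, all pairs of size at most $R$ satisfy*
$$|\Delta_t(\mu,\mu')|\le C\mathcal E(t)R^{q-1}.$$

*Proof.* We may assume that $R$ is large and $\mathcal E(t)R^{q-1}\le1$. Then $R\le t^{1/(40(q-1))}$. Apply (4.2) with $R^{400}\le N<2R^{400}$. Let $A=R^\eta$, where $\eta$ is a small absolute constant.

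We claim that for each term, w.o.p., either the pair is inactive, or it overshoots, or every interval of length $R^{1/2}$ at scale $\rho$ contains a gap, with margin $A$. Given the claim, Lemma 5.1 and Corollary 5.2 bound the sum by $C\mathcal E(t)R^{C+q/2}$. This suffices for $q$ large.

Suppose $i>N/2$; the other case is symmetric, with $\mathsf Z$ in place of $Z$. Let $h,g$ be the profiles of the pair at scale $\rho$. All the evolved measures have size $O(R)$ at scale $t$, w.o.p. In particular all points with $|z|\ge R^3N^{2/3}$ are gaps.

Choose a scale $\rho'\asymp\rho A^{C_1}$, with $C_1$ a large absolute constant. Let $H$ be the profile of $\mu Z_{0,(i-1)\rho-\rho'}$ at scale $\rho'$. Apply Lemma 4.2 to the last stretch of length $t/4$ before each of the two times. If the mass at the start of such a stretch is below $e^{-CRt^{1/3}}$, the pair is w.o.p. inactive. Otherwise, w.o.p., both $h$ and $H$ satisfy (4.1).

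Put $X_z=h(z)+\sup_y[g(y)-|y-z|]$. By (4.1), $X_z\le-3A$ makes $z$ a gap, and $X_z\ge3A$ forces an overshoot. It remains to exclude $|X_z|<3A$ throughout an interval.

Condition on everything except the last block of length $\rho'$. In the interval choose $\lfloor A\rfloor$ points $z_l$, spaced $2A^2$ apart at scale $\rho'$. They fit if $\eta$ is small. Cut halfway between them and apply Lemma 4.1(c).

By (4.1) for $H$, the error kernel $E$ contributes at most $H(z_l)-cA^2$ at $z_l$, at scale $\rho'$, w.o.p. By (L), the main term is w.o.p. at least $H(z_l)-A$. Hence the $h(z_l)$ are w.o.p. within $1$ of independent variables, computed from $Z^{(l)}$ and the mass in the $l$th interval.

Each of these variables lies in a prescribed interval of length $8A$ with probability at most $1/2$. To see this, work at scale $\rho'$ and subtract $H(z_l)$. The data then have size $O(A^2)$, and the interval has length $O(A^{1-C_1/3})$. By (U) and (L), we may assume that it lies in $[-A^2,A^2]$. For the landscape the probability is $O(A^{C-C_1/3})$, by Lemmas 3.2 and 4.3. Passing to $Z$ costs $O(\mathcal E(\rho')A^{2q})=o(1)$.

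Thus all the $|X_{z_l}|$ are below $3A$ with probability at most $2^{-\lfloor A\rfloor}+O(R^{-p})$. A union bound over the intervals proves the claim. ∎

Write $|\theta-\theta'|_t=|\sigma-\sigma'|+|\tau-\tau'|+t^{2/3}|v-v'|$. We now display the dependence of $\epsilon$ and $\mathcal E$ on $\theta$.

**Lemma 5.4.** *For functions of size at most $R$, and $|c|\le1$,*
$$|P_1^{\sigma,\tau}(h,g)-P_1^{\sigma',\tau'}(h,g+c)|\le C\big(|\sigma-\sigma'|+|\tau-\tau'|+|c|\big)R^q.$$
*Consequently, for $|\theta-\theta'|_t\le1$,*
$$\mathcal E(t;\theta')\le\mathcal E(t;\theta)+C|\theta-\theta'|_t+Ct^{-\gamma}.\tag{5.2}$$

*Proof.* The dependence on $c$ is Lemma 3.2. For the other two parameters, take $Z=\mathsf Z^{\sigma',\tau'}$, and let $\delta=|\sigma-\sigma'|+|\tau-\tau'|$.

By Proposition 5.3, pairs of large size contribute at most $\mathcal E(t)/4$ to $\epsilon(t)$. By Lemma 5.1(1), the remaining pairs can be cut off to a fixed compact set at a cost of $\mathcal E(t)/4$. Lemmas 3.1(a) and 4.3 then give
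$$\epsilon(t)\le C\delta+Ct^{-1/5}+\mathcal E(t)/2.$$
By induction, $\mathcal E(t)\le C\delta+Ct^{-\gamma/2}$. Letting $t\to\infty$ gives the first bound.

By Lemma 4.3 it follows that $\epsilon(r;\theta')\le\epsilon(r;\theta)+C|\theta-\theta'|_t+Cr^{-1/5}$ for $r\le t$. This gives (5.2). ∎

## 6. The linearized problem

### 6.1. Compactness

Consider a sequence of pairs $(Z,\mathsf Z)$, admissible up to scales $t_n$, with $(\sigma,\tau)$ convergent. Let $\mathcal E_n\ge\mathcal E(t_n)$ satisfy $\mathcal E_n\to0$. Write $\mu_n\to h$ if the sizes at scale $t_n$ are bounded and $t_n^{-1/3}\mu_n^\flat(t_n^{2/3}\,\cdot)\to h$. We measure time in units of $t_n$.

**Proposition 6.1.** *Along a subsequence there are functions $D_s$, for $s=1,\frac12,\frac14,\dots$, continuous on sets of bounded size, such that*
$$\Delta_s(\mu_n,\mu'_n)/\mathcal E_n\to D_s(h,g)\qquad\text{whenever }\mu_n\to h\text{ and }\mu'_n\to g.$$

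*Proof.* First, if $\mu_n\to h$ and $s$ is a dyadic rational, then $\mu_nZ_{0,s}\to h\circ\mathcal L_{0,s}$ in law. Indeed, test against weighted sums of Lebesgue measure on finitely many intervals and use Lemma 4.3. This gives joint convergence of the suprema over those intervals. The same holds for $Z_{0,s}\mu_n$.

By the Arzelà–Ascoli argument, it suffices to show that two sequences of data with the same limits give values of $\Delta_s/\mathcal E_n$ whose difference tends to zero. We may take $s=1$. By Lemma 5.1(1), a continuous cutoff makes the data compactly supported, with an arbitrarily small error.

For a small dyadic $\delta$, exchange the two end blocks first:
$$\begin{aligned}\Delta_1(\mu,\mu')={}&\mathbb E\Delta_\delta(\mu,Z_{\delta,1}\mu')+\mathbb E\Delta_\delta(\mu\mathsf Z_{0,\delta}Z_{\delta,1-\delta},\mu')\\&+\mathbb E\Delta_{1-2\delta}(\mu\mathsf Z_{0,\delta},\mathsf Z_{1-\delta,1}\mu')+o(\mathcal E_n).\end{aligned}$$

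*The end terms.* Consider the first; the second is symmetric. Apply Lemma 5.1(2) and Corollary 5.2 at scale $\delta$, with $R=1/\delta$ and $A=R^\eta$. As $n\to\infty$, the data converge in law to $(h,g')$, where $g'=\mathcal L_{\delta,1}\circ g$.

If $g\equiv-\infty$ there are no active integers. Otherwise, by (3.1), the rescaled $g'$ w.o.p. satisfies the inequality in (4.1) for $x$ near the support of $h$. Put $r=4A\delta^{1/3}$. Unless there is an overshoot, $h+g'\le r$ everywhere. Every active integer then lies within $O(A)$, at scale $\delta$, of a point where $h+g'\ge-r$.

Let $N$ count the intervals of length $r^2$ that contain such a point. Lemma 3.1(b), and Lemma 3.3 with $\varphi=h-r$, give
$$\mathbb E[N^q;\ h+g'\le r]\le Cr^{1/2}.$$
The limit superior of the absolute value of the first term, divided by $\mathcal E_n$, is therefore at most $C\delta^{-\gamma}(A^{2q}r^{1/2}+\delta)$. For small $\eta$ this tends to zero with $\delta$.

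*The middle term.* By Lemma 4.3, we can replace its arguments by the measures with densities $e^f$ and $e^{f'}$, where $f=\mu^\flat\circ\mathcal L_{0,\delta}$ and $f'=\mathcal L_{1-\delta,1}\circ\mu'^\flat$. The error is $o(\mathcal E_n)$.

Expanding $\Delta_{1-2\delta}$ into blocks of length $\delta$ shows that it is at most $C_\delta\mathcal E_n\,\mathrm{size}^q$, and that it obeys Lemma 5.1(1). So we may raise the rescaled $f,f'$ to at least $-K$, restrict them to $[-K,K]$, and discard the event that they exceed a large constant. The error is an arbitrarily small multiple of $\mathcal E_n$.

What remains is $\mathcal E_n$ times the expectation of a bounded function of the truncated $f$ and $f'$. By Lemma 3.1(b), the laws of these truncations for the two sequences are at total variation distance $o(1)$. ∎

For functions, we define size, inactivity, overshoot and gaps at scale $s$ by applying the earlier definitions to $s^{-1/3}h(s^{2/3}\,\cdot)$ and $s^{-1/3}g(s^{2/3}\,\cdot)$. Passing to the limit in (4.2) and Lemma 5.1 gives the following properties.

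- **(D1)** $D_s$ is continuous on sets of bounded size, and $|D_s|\le Cs^{-\gamma}R^q$ for size at most $R$ at scale $s$.
- **(D2)** $D_s$ is invariant under a common translation or reflection of $h$ and $g$, and under $(h,g)\to(h+c,g-c)$.
- **(D3)** $D_{2s}(h,g)=\mathbb ED_s(h\circ\mathcal L_{0,s},g)+\mathbb ED_s(h,\mathcal L_{0,s}\circ g)$.
- **(D4)** Let $h,g$ be continuous on a closed interval, possibly unbounded, and $-\infty$ elsewhere. Let the size at scale $s$ be at most $R$ and the margin be $R^\eta$. For all $\eta,p>0$, up to $O(s^{-\gamma}R^{-p})$, the value $D_s(h,g)$ vanishes if the pair is inactive or overshoots. At an interior gap, up to the same error,
$$D_s(h,g)=D_s(h_-,g_-)P_s(h_+,g_+)+P_s(h_-,g_-)D_s(h_+,g_+).$$

Let $\mathcal T$ be the vector space of all families $(D_s)$ with these four properties.

### 6.2. A Liouville theorem

**Theorem 6.2.** $\dim\mathcal T\le3$.

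*Proof.* We write the proof for $\sigma=\tau=1$; other values only change constants. Let $m^3$ be a small negative power of two, and put $A=m^{-\eta}$ and $a=mA$. Here $\eta$ is small, and exponents written $A^C$ may depend on $q$ but not on $\eta$.

For floors with $\varphi(0),\varphi'(0)\ge-K$, where $K\ge0$, put
$$I(\varphi,\varphi')=\iint_{h\ge\varphi,\ g\ge\varphi'}D_{m^3}(h,g)\,\nu(dh)\,\nu(dg).$$
We shall find three linear conditions on $D_{m^3}$ which imply
$$|I(\varphi,\varphi')|\le Ce^{CK}m^{7/2}.\tag{6.1}$$
An error is *negligible* if it is $O(e^{CK}m^p)$ for all $p$.

*Step 1: excursions.* Outside a set of negligible mass, the following hold.

- $h(x),g(x)\le A-|x|$ for all $x$.
- On $[-A^2,A^2]$, the increments of $h$ and $g$ over distance $d$ are at most $mA^{1/2}+d/(2m)$.
- There, each oscillates by at most $aA$ over any interval of length $a^2A$.
- The sum $h+g$ does not stay in $[-a,a]$ over an interval of that length.

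Consider the excursions of $h+g$ above $-a$ that reach $-a/2$. There are at most $m^{-3}$ of them. At scale $m^3$, their endpoints are gaps and the pieces between them are inactive, with margin $A/4$.

Let $e$ denote the pair $(h,g)$ restricted to an excursion above $-a$. Let $\ell$ be its length and $\zeta$ the increment of $h$ across it. If $e$ does not reach $-a/2$, set $\mathsf p(e)=1$ and $\mathsf d(e)=0$. If it reaches $a$, set $\mathsf p(e)=\mathsf d(e)=0$. Otherwise set
$$\mathsf p(e)=P_{m^3}(e),\qquad\mathsf d(e)=D_{m^3}(e)\,\mathbf 1\{\ell\le a^2A,\ \operatorname{osc}h\le aA,\ \operatorname{osc}g\le aA\}.$$
By (D1) and (D2), $\|\mathsf d\|_\infty\le Cm^{-3\gamma}A^C$. By (D4), and the absolute bounds for $P$, we may replace $D_{m^3}(h,g)$ in $I$ by
$$\sum_e\mathsf d(e)\prod_{e'\ne e}\mathsf p(e')$$
with negligible error. We may also restrict the sum to excursions that start at a point $x$ with $|x|,|h(x)|\le A+1$. On the exceptional set use Cauchy–Schwarz: the number of upcrossings of $[-a,-a/2]$ in this window has second moment $O(e^{CK}m^{-C})$.

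Let $\mathbf n$ be Itô's excursion measure for $h+g$, times the law of the independent Brownian motion $h-g$. The Palm formula for excursions [P], with the weights defining $\nu$, gives
$$I=c\,e^{2a}\iint_{|x|,|u|\le A+1}\psi^-(x,u,w)\,J(x,u)\,dx\,du+\text{negligible},\qquad w=-a-u,\tag{6.2}$$
$$J(x,u)=\int\mathbf n(de)\,\mathsf d(e)\,e^{-2\ell}\,\mathbf 1\{e\text{ lies above the floors}\}\,\psi^+(x+\ell,u+\zeta,w-\zeta).$$
Here $c$ is an absolute constant, and in the indicator $e$ is placed so that it starts at $x$ with heights $(u,w)$. To define $\psi^\pm(x,u,w)$ for $u+w\le-a$, run the two drifted Brownian motions from $(u,w)$ to the right or left of $x$. Then $\psi^\pm$ is the expectation of $\prod\mathsf p(e')$ on the event that they stay above the floors.

The three conditions are
$$\mathbf n(\mathsf d\,e^{-2\ell})=\mathbf n(\mathsf d\,e^{-2\ell}\ell)=\mathbf n(\mathsf d\,e^{-2\ell}\zeta^2)=0.\tag{6.3}$$
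By reflection symmetry, $\mathbf n(\mathsf d\,e^{-2\ell}\zeta)=0$ automatically. Note also that $\mathbf n(|\mathsf d|)\le C\|\mathsf d\|_\infty/a$.

*Step 2: expansion at the barrier.* The event $\{h+g<a\}$ is decreasing and the floor events are increasing. Harris's inequality therefore gives
$$\psi^\pm(x,u,w)\le2(a-u-w)\,\mathbb P(h\ge\varphi)\,\mathbb P(g\ge\varphi'),\tag{6.4}$$
where the probabilities refer to the relevant half-line.

Let $r_0=aA^6$. Let $r=r(x,u)$ be the largest number $2^jr_0\le1$, $j\ge0$, such that $u-\varphi\ge r$ and $w-\varphi'\ge r$ on $[x-r^2,x+r^2]$. Put $r=r_0$ if there is none. Let $\pi_r^\pm(x,u)$ and $\tilde\pi_r^\pm(x,w)$ be the two probabilities in (6.4) for the lowered floors $\varphi-2r$ and $\varphi'-2r$. We claim that
$$|J(x,u)|\le C\|\mathsf d\|_\infty A^C(a/r)^3\,\pi_r^+(x,u)\,\tilde\pi_r^+(x,w)+\text{negligible}.\tag{6.5}$$

We use the following comparison. Suppose that $0\le x'-x\le Cr^2/A$, that $|u'-u|\le r/2$, and that $\varphi\le u+r/2$ on $[x,x']$. Then the probability of staying above $\varphi$ from $(x',u')$ is at most $\pi_r^+(x,u)$ plus a negligible error. Indeed, a path from $(x,u)$ moves by less than $r/2$ before $x'$, except with negligible probability, and from there we use the same increments.

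If $r=r_0$, this comparison and (6.4) give (6.5) directly.

If $r>r_0$, the excursion cannot touch the floors. Put $r'=r/A^2$. In the definition of $\psi^+$, stop when $h+g$ first reaches $-r'$. The weight vanishes if $h+g$ reaches $a$ first. On the remaining event, up to negligible probability, the stopping time is at most $r'^2A$ and $h,g$ move by at most $r'A$. In particular they do not touch the floors.

So, at the points appearing in $J$, the function $\psi^+$ is an average of its own translates at level $u+w=-r'$, up to a negligible error. The averaging measure does not depend on $(\ell,\zeta)$, by the invariance of $\mathsf p$. Its total mass is at most $Ca/r'$, by gambler's ruin.

Near these translates, $\psi^+$ solves the backward heat equation with constant drift in parabolic cylinders of radius $r'/4$. By (6.4) and the comparison, it is bounded there by $Cr'\pi_r^+\tilde\pi_r^+$, up to a negligible error. Interior derivative estimates expand each translate as
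$$c_0+c_1\zeta+c_2\ell+c_3\zeta^2+O\big((aA/r')^3\,r'\,\pi_r^+\tilde\pi_r^+\big).$$
The polynomial integrates to zero by (6.3). Multiplying the remainder by $Ca/r'$ and by $\mathbf n(|\mathsf d|)$ proves (6.5).

*Step 3: the floors are rarely close.* We have
$$e^{-2u}\,\pi_r^-\pi_r^+(x,u)\,du=\nu\big(h\ge\varphi-2r,\ h(x)\in du\big).$$
This density is at most $Ce^{2K}$, by Markov's inequality for $e^{2(h(0)-h(x))}$, which has mean one. The same holds for $\tilde\pi$, and $e^{-2u-2w}=e^{2a}$.

If $r(x,u)=r\le1/2$, one of the floors comes within $2r$ of the corresponding height on $[x-4r^2,x+4r^2]$. Up to negligible mass, the path then comes within $Ar$ of the lowered floor in that interval. Apply Lemma 3.3 at radius $Ar$ to this path, and the density bound to the other. We obtain
$$\iint_{r(x,u)=r}\pi_r^-\pi_r^+\tilde\pi_r^-\tilde\pi_r^+\,dx\,du\le Ce^{CK}A^Cr^{3-\varepsilon}.$$
When $r\ge cA^{-2}$ the lemma is not needed, since the density bounds alone give this estimate.

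Insert this, (6.4) for $\psi^-$, and (6.5) into (6.2), and sum over $r$:
$$|I|\le Ce^{CK}m^{-3\gamma}A^Ca^{4-2\varepsilon}.$$
For small $\eta$ and $\varepsilon$ this is (6.1).

*Step 4: conclusion.* Take four elements of $\mathcal T$. For each $m$, some linear combination $D^{(m)}$ with a unit coefficient vector satisfies (6.3). Along a subsequence of $m\to0$ the coefficients converge. Let $D$ be the limiting combination.

Fix $s$, and finitely supported floors that are finite at the origin. Iterating (D3) writes $D_s^{(m)}$ as a sum of $s/m^3$ terms. By Lemma 3.4, the integral of each term over $\{h\ge\varphi,\,g\ge\varphi'\}$ is a bounded multiple of the expectation of $I$ at evolved floors. By (3.1), the values of these floors at the origin have uniformly bounded exponential moments. So (6.1) gives
$$\Big|\iint_{h\ge\varphi,\ g\ge\varphi'}D_s^{(m)}\,d\nu\,d\nu\Big|\le Cm^{1/2}.$$
The same integral of $D_s$ therefore vanishes.

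These sets form a generating $\pi$-system, so $D_s=0$ almost everywhere. Every neighborhood of a function of size $R$ contains a set of positive $\nu$-mass consisting of functions of size at most $2R$. By continuity, $D_s=0$ everywhere. The four elements are linearly dependent. ∎

### 6.3. Fitting the parameters

Call $\theta$ *fitted* at scale $t$ if $\Pi^Z_t$ takes the values
$$F(0),\qquad F(\sigma^{-1}\tau^{-1/3}),\qquad F(\tau^{-4/3})$$
on the three pairs $(\delta_0,\delta_0)$, $(\delta_0,e^{-t^{1/3}}\delta_0)$ and $(\delta_0,\delta_{t^{2/3}})$. These are the values of $\Pi^{\mathsf Z}_t$ up to $O(t^{-1/3})$.

The first equation is strictly monotone in $v$, and the other two then determine $\tau$ and $\sigma$. Since $F'>0$, if $\epsilon(t;\theta')$ is small and $t$ is large, there is a unique fitted parameter $\theta_t$, and
$$|\theta_t-\theta'|_t\le C\epsilon(t;\theta')+Ct^{-1/5}.\tag{6.6}$$

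**Proposition 6.3.** *For each $\delta>0$ there is $\mathcal E_0>0$ with the following property. If the polymer is admissible up to $t$, the parameter is fitted at $t$, and $\mathcal E(t)\le\mathcal E_0$, then*
$$\max\{\epsilon(t),\epsilon(t/2)\}\le\delta\,\mathcal E(t).$$

*Proof.* Otherwise take a sequence of counterexamples with $\mathcal E_n=\mathcal E(t_n)\to0$. By Proposition 5.3, the data that witness the failure have bounded size. Proposition 6.1 then gives $D\in\mathcal T$ with $D_1$ or $D_{1/2}$ nonzero. By the fitting, $D_1$ vanishes at the limits of the three pairs above.

Evaluation at those three limits maps $\mathcal T$ onto $\mathbb R^3$. To see this, take $Z$ of landscape type, and change one of $\sigma$, $\tau$, $c=vt^{2/3}$ by an amount $\delta_n\to0$. Let $t_n\to\infty$ rapidly. By Lemmas 5.4 and 4.3, we may apply Proposition 6.1 with $\mathcal E_n=C\delta_n$. The resulting evaluations are nonzero multiples of the three partial derivatives, at $c=0$, of
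$$\Big(F\big(\tfrac{-c}{\sigma\tau^{1/3}}\big),\ F\big(\tfrac{1-c}{\sigma\tau^{1/3}}\big),\ F\big(\tau^{-4/3}-\tfrac{c}{\sigma\tau^{1/3}}\big)\Big).$$
These derivatives are linearly independent.

By Theorem 6.2 the evaluation map is therefore injective. Hence $D=0$, a contradiction. ∎

## 7. Convergence of the partition functions

### 7.1. The initial scale

Put $\theta^*=(1,1,-1/12)$.

**Proposition 7.1.** *For every $\delta>0$ there are a scale $t_1$ and $\beta_0>0$ such that the following holds for $\beta\le\beta_0$. With parameter $\theta^*$, the polymer satisfies (U) and (L) with constant $C_0/4$ at all scales in $[2,t_1]$, and $\mathcal E(t_1;\theta^*)\le\delta$.*

*Proof.* Fix a scale $t\ge2$. The first moment of $Z_{0,t}$ has a Gaussian upper bound. With Jensen's inequality, this gives (U) for $|d|\ge d_0(t)$.

For bounded $d$, the variables in (U) and (L) are uniformly integrable, by the first moment and Lemma A.1. So (I1) transfers the bounds from the stochastic heat equation when $\beta$ is small.

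Pairs of large size contribute less than $\delta$ to $\epsilon(t)$, because $|\Delta_t|\le1$. By (U), pairs of bounded size can be cut off to a compact set with small error, uniformly in $t$. On that set, (I1) and (I2) couple $t^{-1/3}\log Z_{0,t}$ with the rescaled landscape, with a uniform error that tends to zero in probability as $\beta\to0$ and then $t\to\infty$.

By Lemmas 3.2 and 4.3, it follows that $\epsilon(t)\le\delta$ for the finitely many scales in $[\delta^{1/\gamma}t_1,t_1]$, if $t_1$ is large and $\beta$ is small. At smaller scales use $\epsilon\le1$. ∎

### 7.2. Iteration

**Proposition 7.2.** *If $\delta$ is small enough in Proposition 7.1, there is $\theta(\beta)$ with $|\theta(\beta)-\theta^*|_{t_1}\le C\delta$ for which the polymer is admissible at all scales, and*
$$\mathcal E(t;\theta(\beta))\le C\delta\,(t/t_1)^{-\gamma/4}\qquad(t\ge t_1).$$

*Proof.* Write $\mathcal E_t=\mathcal E(t;\theta_t)$. By (6.6) and (5.2), $\mathcal E_{t_1}\le C\delta$. Suppose that the polymer is admissible up to $t$ with parameter $\theta_t$, and that $\mathcal E_t$ is small. By (4.2) with $N=2$, we have $\epsilon(2t;\theta_t)\le C\mathcal E_t$.

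We first check (U) and (L) at scale $2t$, with constant $C_0/4$. Compose two blocks. For (L), restrict the intermediate point to the box halfway between the endpoints and use Jensen's inequality. This bounds both moments at time $2t$ with the larger exponent $t^{-1/3}$.

Converting the upper bound to scale $2t$ multiplies its linear decay rate by nearly $2^{1/3}$. This gives (U) for $|d|\ge d_0$, where $d_0$ is absolute. For bounded $d$, the larger exponent gives uniform integrability. The smallness of $\epsilon(2t;\theta_t)$ then transfers the bounds from $\mathsf Z$, which satisfies them with $C_0/8$.

By (6.6) and (5.2), $|\theta_{2t}-\theta_t|_t\le C\mathcal E_t$ and $\mathcal E_{2t}\le C\mathcal E_t$. We may therefore apply Proposition 6.3 at scale $2t$, with a small absolute constant $\delta'$:
$$\epsilon(2t;\theta_{2t})\le\delta'\mathcal E_{2t},\qquad\epsilon(t;\theta_{2t})\le\delta'\mathcal E_{2t}.$$
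Now (6.6) at scale $t$ improves the parameter bound to $|\theta_{2t}-\theta_t|_t\le C\delta'\mathcal E_{2t}+Ct^{-1/5}$. From the definition of $\mathcal E$ and (5.2),
$$\mathcal E_{2t}\le\max\Big\{\delta'\mathcal E_{2t},\ 2^{-\gamma/2}\big(\mathcal E_t+C\delta'\mathcal E_{2t}+Ct^{-\gamma}\big)\Big\}.$$
Since $t^{-\gamma}\le\mathcal E_t^2$, it follows that $\mathcal E_{2t}\le2^{-\gamma/4}\mathcal E_t$.

The parameter changes are thus summable, with total $O(\delta)$. The changes of $v$ made after scale $t$ alter (U) and (L) at that scale by a factor $e^{O(\delta)}\le2$. So admissibility is preserved and the induction continues. Put $\theta(\beta)=\lim_t\theta_t$ and apply (5.2). ∎

### 7.3. Proof of Theorem 2.1

With $\theta(\beta)=(\sigma,\tau,v)$, set
$$f=\lambda(\beta)+v/n_\beta,\qquad a=\sigma(\tau/n_\beta)^{1/3},\qquad b=\beta^{-2}(\tau/n_\beta)^{2/3}.$$
The fitted parameters do not depend on the choice of $\delta$, and $\delta$ can be taken arbitrarily small as $\beta\to0$. Hence $\theta(\beta)\to\theta^*$. This gives the stated asymptotics.

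Let $t=n/n_\beta\to\infty$, and pass to a subsequence along which $(\sigma,\tau)$ converges. Choose a scale $\rho\asymp t^{1-\varepsilon}$ and write $t=t'+N\rho$, with $\rho\le t'<2\rho$. The interval $[0,t']$ consists of one block of length in $[2,4)$ and at most $\log_2t$ blocks whose lengths are scales at most $\rho$.

Suppose that $\mu_n\to h$ and $\mu_n'\to g$ at scale $t$. By (U), (L) and Lemma A.1, each of these initial blocks changes heights by at most $\rho^{1/3}\log^2t$ and positions by at most $\rho^{2/3}\log^2t$, with probability $1-o(1/\log t)$ on compact windows. Lemma 4.1(a) controls the tails. Hence $\mu_nZ_{0,t'}\to h$ in probability.

Exchanging the other $N$ blocks costs $O(N^{Cq}\mathcal E(\rho))$. This tends to zero for small $\varepsilon$, uniformly in $\beta\le\beta_0$. By Lemmas 4.3 and 3.1,
$$t^{-1/3}\log(\mu_nZ_{0,t}\mu_n')\xrightarrow{(d)}h\circ\mathcal L_{0,1}\circ g,\tag{7.1}$$
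where $\mathcal L$ still carries the parameters $\sigma,\tau$.

Take $\mu_n=\delta_0$. Taking $\mu_n'$ to be a weighted finite sum of point masses, and using $1{:}2{:}3$ scaling, proves part 1.

Taking Lebesgue measure on intervals shows that $\delta_0Z_{0,t}\to\mathcal L_{0,1}(0,\cdot)$ in law. The sizes are tight by Lemma 4.1(a), and the limit has an almost surely unique maximizer [CH]. This proves part 2.

For part 3, take a subsequential limit at all rational points. It has independent increments, and it satisfies the reverse triangle inequality because $\log Z^\omega$ does.

Applying (7.1) over consecutive time intervals identifies the joint limit of the profiles issued from one starting point. The limit of a point value is at most the limiting profile at that point, and by (7.1) it has the same law, so the two are equal. The multi-time marginals from one point are therefore those of the landscape. By [DZ, Theorem 1.1], these three properties characterize the directed landscape. ∎

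## 8. Concluding remarks

### 8.1. Low temperature

Conjecture 2.6 of [AKQ] concerns every $\beta>0$, and we do not prove it in that generality. The smallness of $\beta$ is used to supply a first scale at which the polymer is close to the landscape, through (I1) and (I2). We know no way to find such a scale at a general temperature. Because the proof uses compactness, it also gives no explicit value of $\beta_0$.

### 8.2. Assumptions on moments

The conjecture assumes only five moments. Our bounds (U) and (L) use exponential moments of the environment, so the case of polynomial tails remains open.

## Appendix. A priori estimates

**Proof of Lemma 4.1.** For independent kernels, splitting the intermediate point into boxes gives
$$\|KK'\|_t(x,y)\le C\sum_{j\in\mathbb Z}\|K\|_t(x,j)\,\|K'\|_t(j,y),\tag{A.1}$$
with $C$ independent of $V$. Here we use that the length of a box, raised to the power $t^{-1/3}$, is bounded.

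Let $K$ be a block of length $2^{-j}t$, restricted to displacements at least $\ell t^{2/3}$. Cover by boxes at its own scale, apply (U), and use Jensen's inequality. This gives
$$\|K\|_t(x,y)\le C\exp\big(-V2^{j/3}\max(\ell,|x-y|-2)\big).\tag{A.2}$$

(a) The binary expansion of $s$, with (A.1) and (A.2), gives $\|Z_{0,s}\|_t(x,y)\le N^Ce^{-4|x-y|}$. Sum over source boxes, and then over target boxes $j$ with weights $(2+|j|)^{-2}$. For landscape kernels, use (3.1).

(b) For landscape kernels this follows from (3.1). For the polymer put $d_0=\min(|d|,t^{1/10})$. If $d_0\le V$, the claim follows from (U) and (L). Otherwise split into $N$ blocks, with $w=d_0N^{-1/3}\in[V/4,V/2]$. We have
$$\sum_kC_0e^{-U(k)+1.99wk}\le C_2e^{0.995w^2},$$
with $C_2$ independent of $V$. Use (A.1) at scale $t/N$ with this exponential tilt, and then Jensen's inequality. The left side of (U) is at most
$$C\exp\big((0.995+C_3V^{-2})d_0^2-1.99d_0|d|+Cd_0\big),$$
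with $C_3$ independent of $V$. This proves the upper bound for large $V$.

For the negative moment, restrict the intermediate points to boxes along the straight line. Jensen's inequality and (L) give the bound $(C_0e^{1.005w^2})^N$ at scale $t/N$. Raise this to the power $N^{-1/3}$.

(c) For the polymer, construct $Z^{(l)}$ by resampling the environment outside $S_l$, independently for each $l$. Let $E_z$ collect the paths that visit a lattice cell adjacent to $z$, in $Z$ and in the two neighboring copies.

Put $D=|x-z|+|y-z|$. We may assume that $D$ is large. Such a path has range at least $D/3$. So either some dyadic block of length $2^{-j}t$ has displacement at least $cD2^{-j/4}$, or some block of length $2$ has range at least $cDt^{-1/4}$.

By (A.1) and (A.2), the first alternative contributes at most
$$\sum_jC^{j+1}\exp(-cVD2^{j/12})\le Ce^{-4D}.$$
By the first moment and the reflection principle, the second contributes at most $t^C\exp(-cD^2t^{1/2})$.

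For the landscape, perform the same resampling in exponential last passage percolation. Take a joint subsequential limit, using the convergence of passage times and geodesics [DV]. If no geodesic of $\mathcal L$ or $\mathcal L^{(l)}$ between two points of $S_l$ meets a cut, their passage times agree. We may therefore take $E_z$ to be the sum, over the three landscapes, of
$$\exp\sup_s\,[\mathcal L_{0,s}(x,z)+\mathcal L_{s,t}(z,y)].$$
The required bound follows from (3.1). ∎

**Proof of Lemma 4.2.** At scale $t$, some box within distance $3R^2$ of the origin has profile at least $-3R$. By Lemma 4.1(b), w.o.p. every target interval $J$ of length $\rho^{2/3}$ in the doubled window receives mass at least $\exp(-CR^8t^{1/3})$. Sources beyond distance $R^{10}$ are then negligible. This lower bound and Lemma 4.1(a) also give (4.1) for $y$ outside the doubled window. For landscape kernels, the rest follows from the modulus of continuity in (3.1).

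For the polymer put $A=R^{\eta/10}$; we may assume that $\eta$ is small. Consider a time $t-r$, where $r=2^{-k}t$, and condition on the earlier environment. Work at scale $r$, and take a source box at distance $d\le R^{10}$ from $J$.

By Lemma 4.1(b), w.o.p. the logarithm of its contribution to $J$, relative to its own mass, is at least $-1.01d^2-A$. The part passing at time $t-r/2$ through a box at distance $d'\le2R^{10}$ from $J$ contributes at most
$$A-1.98\big((d-d')^2+d'^2\big).$$
The same lemma makes more distant boxes negligible. If $d'\ge0.6d+A$, the last display is at most $A-1.02d^2-3A^2$. So all such paths together are negligible.

Suppose that paths within distance $d_k$ of $J$ at time $t-2^{-k}t$, measured at that scale, carry a fraction $2^{-k-1}$ of the mass in $J$. Then the same holds at the next step with
$$d_{k+1}=2^{2/3}(0.6d_k+A)+C\le0.96d_k+CA.$$
Starting from $d_0=R^{10}$, we reach $d_k\le CA$ before the scale $r\asymp\rho A^9$. Only polynomially many events in $R$ have been used.

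At this last scale, apply (U) to one target and Lemma 4.1(b) to another within distance $r^{2/3}$. Their profiles at scale $\rho$ differ by at most $CA^5$, while $r^{2/3}\asymp A^6\rho^{2/3}$. Chaining over such steps gives (4.1). ∎

**Lemma A.1.** *Fix $T$ and $L$. For small $\beta$, we have $\mathbb EZ_{0,t}(x,y)^{-1}\le C_{T,L}$ whenever $2\le t\le T$ and $|x-y|\le L$.*

*Proof.* The partition function is affine in each normalized weight $W=e^{\beta\omega-\lambda(\beta)}$. For $0\le p\le1$,
$$\mathbb E\frac1{1+p(W-1)}=1+p^2\,\mathbb E\frac{(W-1)^2}{1+p(W-1)}.$$
The last expectation is $(1+o(1))\beta^2$, uniformly in $p$. For a Gaussian environment at inverse temperature $2\beta$ it is $(4+o(1))\beta^2$. Replacing the weights one at a time, it therefore suffices to treat that Gaussian environment.

There we use the concentration argument of [CaH, MF]. The mean of $Z$ is bounded below. The second moment bounds of [AKQ], at a slightly larger inverse temperature, bound $\mathbb EZ^2$ and $\mathbb E[Z^2|\nabla_\omega\log Z|^2]$. So the set
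$$G=\{Z\ge c,\ |\nabla_\omega\log Z|\le C\}$$
has probability bounded below. By convexity, $\log Z\ge\log c-C\operatorname{dist}(\omega,G)$. Gaussian concentration finishes the proof. ∎
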